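\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\newcommand\Qpbar{\overline{\Q}_p}
\newcommand\Zpbar{\overline{\Z}_p}
\newcommand\sO{\mathcal{O}}
\newcommand\sS{\mathcal{S}}
\newcommand\gp{\mathfrak{p}}
\newcommand\gl{\mathfrak{l}}
\newcommand\rhobar{\bar\rho}
\newcommand\Vbar{\overline{V}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Frob{\mathrm{Frob}}
\newcommand\tr{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Semisimplicity of $U_p$]{On the semisimplicity of $U_p$ in almost all weights}
\author{Claude}
\date{Autonomous unpublished manuscript}


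\begin{abstract}
We prove the conjecture of Coleman and Edixhoven on the semisimplicity of $U_p$
in level $\Gamma_0(Np)$ for all weights outside a set with $O(\log^* X)$ elements
up to $X$. Here $p \nmid N$ is any odd prime if $N$ is square-free, and any
sufficiently large prime in general. The proof rests on an upper bound for
slopes which needs no hypothesis on the residual representation.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the roots of the Hecke polynomial $T^2 - a_pT + p^{k-1}$ of a
newform $f$ of weight $k$, trivial character and level prime to $p$. These roots
are expected always to be distinct. Equivalently, $U_p$ should be diagonalizable
on the oldforms attached to $f$, or again, the crystalline Frobenius on the motive of
$f$ should be semisimple. Coleman and Edixhoven \cite{CE} proved this in weight 2,
and showed that in higher weight it follows from Tate's semisimplicity conjecture.
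It remains open in every even weight $k > 2$.

Two kinds of partial results are available. For fixed level and fixed $p$,
effective equidistribution \cite{MS} shows that there are $O(k/\log k)$
counterexamples of weight $k$, but it does not exclude them in any weight. The
other approach is $p$-adic. A double root forces $a_p$ to have slope $(k-1)/2$,
whereas Gouv\^ea \cite{Gouvea} observed in level 1 that the slopes are almost
always at most $(k-1)/(p+1)$. When the mod $p$ representation of $f$ is
\emph{reducible} at $p$ there are local bounds of this kind \cite{BLZ, BL, Arsovski},
and under further hypotheses Gouv\^ea's bound itself is known \cite{LTXZ, Wang}.
When it is irreducible at $p$ no local bound is possible, since $a_p$ may vanish.
Calegari and Talebizadeh Sardari \cite{CS} proved that, in a given level and for odd $p$,
it vanishes for only finitely many non-CM forms of even weight. Their theorem
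does not bound the slopes of the other forms.

We obtain such a bound here. A large slope makes the local Galois representation
of $f$ highly congruent to its twist by the unramified quadratic character. Our
main result says that this can happen in only two ways. Either the \emph{weight}
of $f$ is $p$-adically close to one of finitely many points, or the approximate
self-twist is global. It follows that the conjecture of Coleman and Edixhoven holds
in all weights outside finitely many sequences, each growing like a tower of
exponentials.

We do not settle the conjecture in full. We cannot show that these sequences are
empty, or even finite, and our constants are not effective. We also leave aside
$p = 2$, non-trivial characters, and, for some non-square-free levels, finitely many odd
primes.

\section{Statement of results}
\label{statements}

Fix an odd prime $p$ and an integer $N \geq 1$ prime to $p$. Let $v$ be the
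valuation on $\Qpbar$ with $v(p) = 1$. By a \emph{newform} we mean a normalized
cuspidal newform $f = \sum a_nq^n$ of even weight $k \geq 2$, trivial character
and level dividing $N$, together with an embedding of its Hecke field in $\Qpbar$.
Its slope is $v(a_p)$. All constants may depend on $N$ and $p$.

Let $G_p = \Gal(\Qpbar/\Q_p)$ and let $\chi$ be the cyclotomic character. For
$v(a) > 0$ let $V_{k,a}$ be the irreducible two-dimensional crystalline
representation of $G_p$ with Hodge--Tate weights $0$, $k-1$ and determinant
$\chi^{k-1}$, on whose dual the crystalline Frobenius has trace $a$. Write $\Vbar_{k,a}$
for its semisimplified reduction, and set
\begin{equation}
  m_k = \inf \{ m \geq 0 \> : \> \Vbar_{k,a} \cong \Vbar_{k,0}
        \text{ whenever } v(a) > m \}.
\end{equation}
The main theorem of Bergdall and Levin \cite{BL} is that
\begin{equation}
  \label{BL-bound}
  m_k \leq \lfloor (k-1)/p \rfloor .
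\end{equation}

Let $\sS$ be the finite set of imaginary quadratic fields $K$ such that $p$ is
inert in $K$, and $\ell^2 \mid N$ for every prime $\ell$ ramified in $K$. This set
is empty if $N$ is square-free, and more generally if every prime whose square
divides $N$ is congruent to 1 modulo 4.

\begin{thm}
  \label{slopes}
  There are a finite non-empty set $Z \subset \Z_p$ and a constant $C > 0$ with the
  following property. Put
  \begin{equation}
    \delta(k) = C \Big( 1 + \max_{\kappa \in Z} v(k - \kappa) \Big).
  \end{equation}
  If $f$ is a newform of weight $k$ with $v(a_p) > m_k + \delta(k)$, then there is
  a field $K \in \sS$ such that
  \begin{equation}
    \label{global-twist}
    v(a_q) \geq v(a_p) - m_k - \delta(k)
  \end{equation}
  for all primes $q \nmid Np$ inert in $K$. In particular if $\sS$ is empty then
  every newform satisfies $v(a_p) \leq m_k + \delta(k)$.
\end{thm}

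The set $Z$ cannot be dispensed with. For instance there is a form of weight 4
and level 154 with $a_3 = 0$ (see \cite[Section 1.2]{CS}), so $4 \in Z$ when
$N = 154$ and $p = 3$.

Call a set of positive integers \emph{lacunary} if there are $c > 0$ and a finite
subset of $\Z_p$ such that all but finitely many of its elements $k$ satisfy
$v(k - \kappa) \geq ck$ for some $\kappa$ in this subset. If $k < k'$ both satisfy
this inequality for the same $\kappa$, then $v(k' - k) \geq ck$, so $k' > p^{ck}$.
Hence a lacunary set has $O(\log^* X)$ elements up to $X$. Here $\log^* X$ is the
number of times one must apply the logarithm to $X$ to reach a number at most 1.

\begin{cor}
  \label{gouvea}
  Suppose that $\sS$ is empty.
  \begin{enumerate}
    \item Outside a set of weights with $O(\log X)$ elements up to $X$, every
          newform of weight $k$ has slope at most $m_k + O(\log k)$.
    \item For each $\epsilon > 0$, the set of weights $k$ in which some newform has
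          slope greater than $m_k + \epsilon k$ is lacunary.
  \end{enumerate}
\end{cor}

For $p > 3$ and even $k$, Arsovski's preprint \cite{Arsovski} improves
(\ref{BL-bound}) to $m_k \leq (k-1)/(p+1) + O(\log k)$. With this the corollary
gives Gouv\^ea's bound, up to a logarithmic term, for \emph{all} forms in almost all
weights. This includes irregular primes such as $p = 59$ in level 1, where the exact
bound fails already in weight 16. We make no other use of \cite{Arsovski}.

Say that $f$ is \emph{supersingular} at $p$ if $v(a_p) \geq (k-1)/2$ for every
embedding of its Hecke field. For such forms we can usually rule out
(\ref{global-twist}) even when $\sS$ is not empty. Suppose that for each
$K \in \sS$ one can choose an odd prime $q_K \nmid Np$, inert in $K$, such that
\begin{equation}
  \label{small-primes}
  Q := \prod_{K \in \sS} q_K \> < \> p^{1 - 2/p}.
\end{equation}
This condition holds trivially when $\sS$ is empty. For any given $N$ it holds
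for all large $p$, since $\sS$ lies in a finite set of fields depending only on $N$.

\begin{thm}
  \label{supersingular}
  Assume (\ref{small-primes}). Then the weights of the non-CM newforms that are
  supersingular at $p$ form a lacunary set.
\end{thm}

\begin{cor}
  \label{semisimple}
  Assume (\ref{small-primes}). Then for all even $k$ outside a lacunary set:
  \begin{itemize}
    \item $T^2 - a_pT + p^{k-1}$ has distinct roots for every newform of weight $k$;
    \item $U_p$ is semisimple on $S_k(\Gamma_0(Np))$.
  \end{itemize}
\end{cor}

In these weights, therefore, the Frobenius at $p$ acts semisimply on the
crystalline and on all the $\ell$-adic realizations, $\ell \neq p$, of the motive of every newform.

The proof of Theorem~\ref{slopes} builds on \cite{CS}. We use the finiteness theorem proved
there, as well as the method of specializing to weight one, which goes back to
Ghate and Vatsal \cite{GV}. What we add is a control of the locally induced
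deformations modulo high powers of $p$, including near the CM families, and an
archimedean estimate which disposes of those families.

\section{Local Self-twists}
\label{local}

In this section we show that a large slope makes $V_{k,a}$ nearly induced.

Let $H \subset G_p$ be the Galois group of the unramified quadratic extension
$\Q_{p^2}$. By \cite[Proposition 3.1.2]{Breuil}, $V_{k,0}$ is induced from a
character of $H$ which agrees on inertia with $\varepsilon^{k-1}$, where
$\varepsilon$ is the $\Z_{p^2}^\times$-valued Lubin--Tate character. Since $k$ is
even, $p+1$ does not divide $k-1$. So $\Vbar_{k,0}$ is absolutely irreducible, and
its restriction to $H$ is a sum of two distinct characters.

\begin{prop}
  \label{schwarz}
  Let $k$ be even and $v(a) > m_k$. Then for all $g \in G_p$,
  \begin{equation}
    v \big( \tr V_{k,a}(g) - \tr V_{k,0}(g) \big) \geq v(a) - m_k.
  \end{equation}
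\end{prop}

\begin{proof}
Let $\mathcal{X}$ be the set of $a$ with $\Vbar_{k,a} \cong \Vbar_{k,0}$. Since
$\Vbar_{k,0}$ has only scalar endomorphisms, a theorem of Rozensztajn
\cite[Theorem A]{Roz} applies. It says that $\mathcal{X}$ is a finite union of open
discs with finitely many closed discs removed, and that the weight $k$ crystalline
deformation ring of $\Vbar_{k,0}$ with determinant $\chi^{k-1}$ becomes, after inverting $p$, the
ring of bounded analytic functions on $\mathcal{X}$. Thus
$a \mapsto \tr V_{k,a}(g)$ is analytic on $\mathcal{X}$, and its values are integral.

Let $m > m_k$ be rational. The disc $v(a) > m$ lies in $\mathcal{X}$, so on it our function
is a power series $\sum c_na^n$ with $v(c_n) + nm \geq 0$. For $a$ in this disc and
$n \geq 1$ we get $v(c_na^n) \geq v(a) - m$. Now let $m$ tend to $m_k$.
\end{proof}

As $p$ is odd we may write $1 + p\Z_{p^2} = (1 + p\Z_p) \times U$, where
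$U \cong \Z_p$ consists of the elements of norm 1. Fix a topological generator $u$
of $U$, and an element $\sigma$ of the wild inertia group with
$\varepsilon(\sigma) = u$. Then $\chi(\sigma) = 1$, and $V_{k,0}(\sigma)$ has
eigenvalues $u^{\pm(k-1)}$.

Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside
$Np\infty$. We regard representations of $G$ as representations of $G_p$ through a
fixed map $G_p \rightarrow G$. Let $\rho_f$ be the representation of $G$ attached
to a newform $f$, so that $\tr \rho_f(\Frob_q) = a_q$ and $\det \rho_f = \chi^{k-1}$.
Write $\chi = \omega \langle \chi \rangle$, with $\omega$ the Teichm\"uller
character, and put
\begin{equation}
  \rho_f^\circ = \rho_f \otimes \langle \chi \rangle^{(1-k)/2}.
\end{equation}
This has the same reduction as $\rho_f$, and its determinant is $\omega^{k-1}$.

\begin{cor}
  \label{approximate}
  Let $f$ be a newform with $n_f := v(a_p) - m_k > 0$. Then
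  $\rhobar_f|_{G_p} \cong \Vbar_{k,0}$, and
  \begin{eqnarray}
    v \big( \tr \rho_f^\circ(g) \big) & \geq & n_f
       \quad \text{for all } g \in G_p \smallsetminus H, \\
    v \big( \tr \rho_f^\circ(\sigma) - u^{k-1} - u^{1-k} \big) & \geq & n_f.
  \end{eqnarray}
\end{cor}

\begin{proof}
We have $\rho_f|_{G_p} \cong V_{k,a_p}$ by \cite{Scholl} and
\cite[Proposition 3.1.1]{Breuil}. The trace of $V_{k,0}$ vanishes outside $H$, and
$\langle \chi \rangle$ takes unit values and is trivial on $\sigma$. So the
inequalities follow from Proposition~\ref{schwarz}.
\end{proof}

\section{Locally Induced Deformations}
\label{global}

Let $\rhobar$ be the reduction of a newform with $n_f > 0$. It is absolutely
irreducible, already on $G_p$. Choose a finite field $\F \supset \F_{p^2}$ over which
$\rhobar$ and all its eigenvalues are defined, and let $\sO = W(\F) \subset \Zpbar$.
Each newform $f$ with $\rhobar_f \cong \rhobar$ gives a homomorphism from the universal
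deformation ring of $\rhobar$, as a representation of $G$, to $\Zpbar$, namely the one
classifying $\rho_f^\circ$. Let $\T$ be the quotient of the universal ring by the
intersection of the kernels of these maps. It is a complete local Noetherian
$\sO$-algebra, topologically generated by the traces of a representation
\begin{equation}
  \rho : G \longrightarrow \GL_2(\T),
\end{equation}
and $\det \rho$ is the Teichm\"uller lift of $\det \rhobar$. We write
$x_f : \T \rightarrow \Zpbar$ for the point attached to $f$.

Set $\tau = \tr \rho(\sigma)$, and let $I \subset \T$ be the ideal generated by
the elements $\tr \rho(g)$ with $g \in G_p \smallsetminus H$. For a quadratic field $K$
unramified outside $Np$ let $G_K$ be the corresponding subgroup of $G$. The aim of
this section is to prove the following.

\begin{prop}
  \label{annihilator}
  There is a non-zero polynomial $P$ with coefficients in $\sO$ such that either
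  \begin{itemize}
    \item[(i)] $P(\tau) \in I$, or
    \item[(ii)] there is a field $K \in \sS$ such that $P(\tau) \tr \rho(g) \in I$
                for all $g \in G \smallsetminus G_K$.
  \end{itemize}
\end{prop}

We begin by describing $\rho$ over $B = \T/I$. Choose $h_0 \in H$ such that
$\rhobar(h_0)$ has distinct eigenvalues. By Hensel's lemma there is a basis in
which $\rho(h_0)$ is diagonal. Let $\rho_{ij}(g)$ be the matrix entries in this
basis. If $g \in G_p \smallsetminus H$, then both $\tr \rho(g)$ and $\tr \rho(h_0g)$
vanish in $B$. The diagonal entries of $\rho(h_0)$ differ by a unit, so
$\rho_{11}(g) = \rho_{22}(g) = 0$ in $B$. Thus over $B$ the representation $\rho$ is
anti-diagonal on $G_p \smallsetminus H$, and hence diagonal on $H$. That is,
$\rho|_{G_p}$ is induced from the character $\theta = \rho_{11} : H \rightarrow B^\times$.

View $\theta$ as a character of
\begin{equation}
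  \Q_{p^2}^\times = p^{\Z} \times \mu_{p^2-1} \times (1 + p\Z_p) \times U.
\end{equation}
The determinant of the induced representation is $\theta|_{\Q_p^\times}$ times the
unramified quadratic character. It follows that on the first three factors $\theta$ is the Teichm\"uller
lift of its reduction. In particular $\theta$ has finite order at any
point where $\theta(\sigma)$ does. We make $B$ into an algebra over
$\Lambda = \sO[[t]]$ by sending $1 + t$ to $\theta(\sigma)$. Then
\begin{equation}
  \label{tau}
  \tau = (1+t) + (1+t)^{-1} \quad \text{in } B.
\end{equation}

We need two results from the literature. The first is \cite[Lemma 2.5.1]{CS}.

\begin{thm}[Calegari, Talebizadeh Sardari]
  \label{finite}
  Let $\rhobar$ be a modular representation of $G$ whose restriction to $G_p$ is
  $\Vbar_{k,0}$ with $k$ even. Let $R$ be the ring classifying the deformations of
  $\rhobar$ whose restriction to $G_p$ is induced from a character $\theta$ of $H$,
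  with $\theta(p)$ a Teichm\"uller lift. Then $R$ is finite over
  $\sO[[1 + p\Z_{p^2}]]$, which acts through $\theta$.
\end{thm}

In \cite{CS} this appears in the course of an argument in which $\rhobar$ arises
from forms with $a_p = 0$. The lemma itself concerns only $\rhobar$, and that
assumption serves to provide the two hypotheses just stated. Since $B$ is a quotient
of $R$, we see that $B$ \emph{is finite over} $\Lambda$.

The second is \cite[Theorem 1.0.4]{Pan}. A representation is called pro-modular if
it is attached to a $\Qpbar$-point of the Hecke algebra of the completed cohomology of
modular curves of some tame level.

\begin{thm}[Pan]
  \label{weight-one}
  An irreducible pro-modular representation which is Hodge--Tate at $p$ with weights
  $0, 0$ comes from a classical eigenform of weight one.
\end{thm}

Such a representation has finite image \cite{DS}. Each $\rho_f$ is pro-modular of
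tame level $N$. So is $\rho_f^\circ$, because completed cohomology is stable under
twisting by continuous characters of $\Gal(\Q(\mu_{p^\infty})/\Q)$. Hence $\T$ is a
quotient of the completed Hecke algebra with coefficients in $\sO$, and all its
$\Qpbar$-points are pro-modular.

Call a prime $\gp$ of $B$ \emph{dominant} if $\Lambda \rightarrow B/\gp$ is injective.
Fix an element $s \in G_p \smallsetminus H$. The next lemma follows the argument of
\cite{GV} and \cite{CS}.

\begin{lemma}
  \label{CM}
  Suppose that $B$ has a dominant prime. Then there is a field $K \in \sS$ such
  that, for every dominant prime $\gp$, the restriction of $\rho$ to $G_K$ is
  diagonal modulo $\gp$.
\end{lemma}

\begin{proof}
Let $\gp$ be dominant and put $A = B/\gp$. Let $\zeta$ be a root of unity of
$p$-power order greater than 5. As $A$ is finite over $\Lambda$, there is a
point $x : A \rightarrow \Qpbar$ with $x(1+t) = \zeta$. The corresponding
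representation $\rho_x$ is irreducible and has finite image on $G_p$. By
Theorem~\ref{weight-one} it has finite image on $G$.

The projective image of $\rho_x(\sigma)$ has order greater than 5. So the
projective image of $\rho_x$ is not $A_4$, $S_4$ or $A_5$, and it must be dihedral.
Let $K$ be the quadratic field corresponding to its cyclic subgroup of index 2.
The projective image of $H$ is cyclic of order greater than 2, so $H \subset G_K$.
On the other hand $\rho_x(G_K)$ is abelian and $\rho_x|_{G_p}$ is irreducible, so
$s \notin G_K$. Thus $p$ is inert in $K$. Moreover $\rho_x(G_K)$ commutes with
$\rho_x(h_0)$, and so it is diagonal.

It follows that $\rhobar$ is diagonal on $G_K$ and anti-diagonal on $G_Ks$. This
characterizes $K$, which is therefore independent of $x$ and of $\gp$. For $g \in G_K$ the
entries $\rho_{12}(g)$ and $\rho_{21}(g)$ vanish at points lying over infinitely many
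$\zeta$. But a non-zero element of $A$ divides a non-zero element of $\Lambda$, and the
latter has only finitely many zeros. So these entries are zero in $A$.

It remains to see that $K \in \sS$. If $\ell \neq p$ and $\ell^2 \nmid N$, then
inertia at $\ell$ acts unipotently in $\rhobar$, and so has trace $2 \neq 0$. It
therefore lies in $G_K$, and $\ell$ is unramified in $K$. Finally consider the
character
\begin{equation}
  \label{Psi}
  \Psi = \rho_{11}/\rho_{22} : G_K \longrightarrow A^\times.
\end{equation}
It satisfies $\Psi(sgs^{-1}) = \Psi(g)^{-1}$, and it has infinite order because
$\Psi(\sigma) = (1+t)^2$. The group $A^\times$ is the product of a finite group and a pro-$p$
group. By class field theory the maximal abelian pro-$p$ quotient of $G_K$ is
finitely generated over $\Z_p$, and its minus part has rank 0 if $K$ is real and rank 1 if $K$ is
imaginary. Hence $K$ is imaginary.
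\end{proof}

Lemma~\ref{CM} by itself would give (ii) only with $\tr \rho(g)$ replaced by some
power of it, which is too weak for Theorem~\ref{supersingular}. To remove this
power we use the off-diagonal cocycle of Ribet \cite{Ribet}. For the role of
anticyclotomic class groups in the ordinary case see \cite{CWE}.

\begin{lemma}
  \label{reduced}
  Let $K$ be as in Lemma~\ref{CM}, and let $J \subset B$ be the ideal generated by
  the $\rho_{12}(g)$ and $\rho_{21}(g)$ with $g \in G_K$. Then $J_\gp = 0$ for every
  dominant prime $\gp$.
\end{lemma}

\begin{proof}
We keep the notation $A$ and $\Psi$. Since $\rho(s)$ is anti-diagonal,
$\rho_{21}(g)$ is a unit times $\rho_{12}(sgs^{-1})$. So $J$ is generated by the
$\rho_{12}(g)$ alone. Let $M$ be the quotient of $J/\gp J$ by its $A$-torsion.
By Nakayama's lemma it is enough to show that $M = 0$.

For $g \in G_K$ the entry $\rho_{22}(g)$ is a unit. Let $\beta(g)$ be the image
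of $\rho_{12}(g)/\rho_{22}(g)$ in $M$. As $J \subset \gp$, matrix multiplication gives
\begin{equation}
  \label{cocycle}
  \beta(gh) = \beta(g) + \Psi(g) \beta(h) \qquad (g, h \in G_K).
\end{equation}
The function $\beta$ is continuous, it vanishes on $H$, and its values generate $M$.

Let $K_\infty$ be the extension of $K$ cut out by $\Psi$, and let $G_\infty = \ker \Psi$.
We saw above that $\Gal(K_\infty/K)$ is the product of $\Z_p$ and a finite group. The
closed subgroup $\Gamma$ generated by $\sigma$ is isomorphic to $\Z_p$ and has finite
index. By (\ref{cocycle}), $\beta$ restricts to a homomorphism on $G_\infty$, and
\begin{equation}
  \label{equivariant}
  \beta(ghg^{-1}) = \Psi(g) \beta(h) \qquad (g \in G_K, \ h \in G_\infty).
\end{equation}

We claim that this homomorphism is everywhere unramified. There is just one prime of
$K$ above $p$, and its decomposition groups are the conjugates of $H$. So at $p$ the
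claim follows from (\ref{equivariant}). Now let $\gl$ be a prime of $K$ dividing $N$,
of norm $N\gl$, and let $\phi$ be a Frobenius element at $\gl$. The character $\Psi$
is trivial on an open subgroup of the inertia group at $\gl$. Conjugation by $\phi$ acts on
the maximal pro-$p$ quotient of this subgroup by $N\gl$. Hence
\begin{equation}
  \big( \Psi(\phi) - N\gl \big) \beta(h) = 0
\end{equation}
for all $h \in G_\infty$ in the inertia group. Some positive power of $\Psi(\phi)$ equals
$(1+t)^e$ with $e \in \Z_p$. This element of $\Lambda \subset A$ has constant term 1,
so it is not a positive power of $N\gl$. Thus $\Psi(\phi) \neq N\gl$. Since $M$ is
torsion-free we get $\beta(h) = 0$, which proves the claim.

Therefore $\beta|_{G_\infty}$ factors through the Galois group of the maximal
unramified abelian pro-$p$ extension of $K_\infty$. By Iwasawa's theorem
\cite[Section 13.3]{Washington} this is a finitely generated torsion
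$\Z_p[[\Gamma]]$-module. Say it is killed by $F(\sigma - 1)$, with $F$ a non-zero power
series. By (\ref{equivariant}), the non-zero element $F((1+t)^2 - 1)$ of $\Lambda$ kills
$\beta(G_\infty)$. So $\beta$ vanishes on $G_\infty$.

Now $\beta$ is a cocycle on the abelian group $\Gal(K_\infty/K)$. Comparing
$\beta(\sigma g)$ with $\beta(g \sigma)$ we obtain
\begin{equation}
  \big( \Psi(\sigma) - 1 \big) \beta(g) = \big( \Psi(g) - 1 \big) \beta(\sigma) = 0
\end{equation}
for all $g \in G_K$, since $\sigma \in H$. As $\Psi(\sigma) \neq 1$ it follows that
$\beta = 0$, and so $M = 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{annihilator}]
Let $L$ be the fraction field of $\Lambda$. The primes of the finite $L$-algebra
$B \otimes_\Lambda L$ are the dominant primes of $B$. If there are none then
$B \otimes_\Lambda L = 0$. Otherwise $J \otimes_\Lambda L = 0$ by Lemma~\ref{reduced}.
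Both $B$ and $J$ are finite over $\Lambda$, so a non-zero element of $\Lambda$ kills $B$
in the first case and $J$ in the second.

The ring $\Lambda$ is free of rank 2 over $\sO[[t^2/(1+t)]]$, and $t^2/(1+t)$ maps to
$\tau - 2$ by (\ref{tau}). Taking the norm and applying Weierstrass preparation, we may
replace the annihilating element by $P(\tau)$, for a non-zero polynomial $P$. In the first
case this gives (i). In the second we have, for $g \in G_K$,
\begin{equation}
  \tr \rho(gs) = \rho_{12}(g) \rho_{21}(s) + \rho_{21}(g) \rho_{12}(s) \in J,
\end{equation}
which gives (ii).
\end{proof}

\section{Slopes and Weights}

We now combine the last two sections.

\begin{proof}[Proof of Theorem~\ref{slopes}]
Only finitely many $\rhobar$ arise from newforms of level dividing $N$
\cite{Jochnowitz}. Let $P$ be the product of the polynomials of
Proposition~\ref{annihilator}, over those $\rhobar$ which arise from a form with
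$n_f > 0$. Consider the function
\begin{equation}
  \Phi(y) = P(u^{y-1} + u^{1-y}) \qquad (y \in \Z_p).
\end{equation}
Since $v(\log u) = 1$, it is given by a power series converging on $\Z_p$. It is
not identically zero, because $u^{y-1} + u^{1-y}$ takes infinitely many values. By
Strassmann's theorem it has finitely many zeros in $\Z_p$. Let $Z$ be a finite non-empty
subset of $\Z_p$ containing them. After dividing $\Phi$ by suitable powers of the $y - \kappa$
with $\kappa \in Z$, we are left with a continuous function without zeros on the compact
set $\Z_p$. Hence for a suitable $C$ we have
\begin{equation}
  \label{Phi-bound}
  v(\Phi(k)) \leq \delta(k) \quad \text{for all } k.
\end{equation}

Let $f$ be a newform with $n_f > \delta(k)$, and apply Section~\ref{global} to
$\rhobar = \rhobar_f$. Let $\mathfrak{a} \subset \Zpbar$ be the ideal of elements of
valuation at least $n_f$. Corollary~\ref{approximate} says that
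\begin{equation}
  x_f(I) \subset \mathfrak{a} \qquad \text{and} \qquad
  x_f(P(\tau)) \equiv \Phi(k) \pmod{\mathfrak{a}}.
\end{equation}
In case (i) of Proposition~\ref{annihilator} we would get $v(\Phi(k)) \geq n_f$,
contradicting (\ref{Phi-bound}). So we are in case (ii), for some $K \in \sS$. If
$q \nmid Np$ is inert in $K$ then $\Frob_q \notin G_K$, and $\tr \rho_f^\circ(\Frob_q)$ is a unit times $a_q$.
Thus $\Phi(k) a_q \in \mathfrak{a}$, and $v(a_q) \geq n_f - \delta(k)$ as desired.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gouvea}]
For each $\kappa \in Z$ and $j \geq 0$, at most one integer $k$ with
$p^j \leq k < p^{j+1}$ satisfies $v(k - \kappa) > j$. For all remaining $k$ we have
$\delta(k) = O(\log k)$, which proves (1). For (2), a slope greater than
$m_k + \epsilon k$ forces $\delta(k) > \epsilon k$, and the $k$ with this property form a
lacunary set.
\end{proof}

\section{Supersingular Forms}

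For a supersingular form, Theorem~\ref{slopes} applies at all the places above $p$ at
once. We shall play this off against Deligne's bound, in order to show that some fixed
Fourier coefficient is exactly zero. We may then appeal to \cite[Theorem 1.0.1]{CS}:
\emph{for each odd prime $q \nmid N$, only finitely many non-CM eigenforms of level $N$
and even weight have $a_q = 0$.}

\begin{proof}[Proof of Theorem~\ref{supersingular}]
By (\ref{small-primes}) the number
\begin{equation}
  \eta = \frac{1}{2} - \frac{1}{p} - \frac{1}{2} \log_p Q
\end{equation}
is positive. The weights $k$ with $\delta(k) \geq \eta(k-1)/2$ form a lacunary set. So it
suffices to show that only finitely many non-CM supersingular newforms $f$ have a weight $k$
with $\delta(k) < \eta(k-1)/2$.

Let $f$ be such a form and let $E$ be its Hecke field. For every embedding
$\iota : E \rightarrow \Qpbar$ we have, using (\ref{BL-bound}),
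\begin{equation}
  \label{excess}
  v(\iota a_p) - m_k - \delta(k)
    \> \geq \> (k-1) \Big( \frac{1}{2} - \frac{1}{p} - \frac{\eta}{2} \Big)
    \> = \> \frac{k-1}{2} \big( \log_p Q + \eta \big) \> > \> 0.
\end{equation}
If $\sS$ is empty this already contradicts Theorem~\ref{slopes}. Otherwise let $r$ be the
cardinality of $\sS$, and consider the algebraic integer
\begin{equation}
  b = \prod_{K \in \sS} a_{q_K} \in E.
\end{equation}
For each $\iota$, Theorem~\ref{slopes} shows that some factor of $\iota b$ has valuation at
least $\frac{k-1}{2}(\log_p Q + \eta)$. The factor may depend on $\iota$, but the others are
integral. So if $b \neq 0$ then
\begin{equation}
  |N_{E/\Q}(b)| \geq \big( Q^{(k-1)/2} \, p^{\eta(k-1)/2} \big)^{[E:\Q]}.
\end{equation}
On the other hand Deligne's bound $|a_q| \leq 2q^{(k-1)/2}$ gives
\begin{equation}
  |N_{E/\Q}(b)| \leq \big( 2^r Q^{(k-1)/2} \big)^{[E:\Q]}.
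\end{equation}
Thus either $p^{\eta(k-1)/2} \leq 2^r$, which bounds $k$, or $a_{q_K} = 0$ for some
$K \in \sS$. By the theorem just quoted, the latter holds for only finitely many non-CM forms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{semisimple}]
If the Hecke polynomial of $f$ has a double root then $a_p^2 = 4p^{k-1}$, so $f$ is
supersingular at $p$ and $a_p \neq 0$. Such a form does not have CM. Indeed $p$ would be unramified
in the CM field, and $a_p$ would be zero if $p$ were inert and a $p$-adic unit if $p$ were
split. The first statement now follows from Theorem~\ref{supersingular}.

For the second, decompose $S_k(\Gamma_0(Np))$ according to the newforms of level dividing
$Np$. On a summand which is new at $p$ the operator $U_p$ is a scalar. On the summand attached
to a form of level prime to $p$ it is killed by the Hecke polynomial of that form, which has
distinct roots.
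\end{proof}

\begin{remark}
The only obstacle to replacing ``lacunary'' by ``finite'' in Theorem~\ref{supersingular} and
Corollary~\ref{semisimple} is that an element of $Z$ might be extremely well approximated by
positive integers. If for instance the elements of $Z$ are algebraic over $\Q$, then
Liouville's inequality gives $\delta(k) = O(\log k)$ for $k \notin Z$, and the exceptional sets
are finite. We do not know how to prove such a Diophantine property of $Z$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Arsovski} B. Arsovski, \emph{Limiting measures of supersingularities},
preprint, arXiv:1911.12220.

\bibitem{BL} J. Bergdall and B. Levin, \emph{Reductions of some two-dimensional crystalline
representations via Kisin modules}, Int. Math. Res. Not. (2022); arXiv:1908.09036.

\bibitem{BLZ} L. Berger, H. Li and H. J. Zhu, \emph{Construction of some families of
2-dimensional crystalline representations}, Math. Ann. 329 (2004), 365--377.

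\bibitem{Breuil} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de
$\GL_2(\Q_p)$, II}, J. Inst. Math. Jussieu 2 (2003), 23--58.

\bibitem{CS} F. Calegari and N. Talebizadeh Sardari, \emph{Vanishing Fourier coefficients of
Hecke eigenforms}, Math. Ann. 381 (2021); arXiv:2003.07570.

\bibitem{CWE} F. Castella and C. Wang-Erickson, \emph{Class groups and local
indecomposability for non-CM forms}, J. Eur. Math. Soc. 24 (2022).

\bibitem{CE} R. Coleman and B. Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator
on modular forms}, Math. Ann. 310 (1998), 119--127.

\bibitem{DS} P. Deligne and J.-P. Serre, \emph{Formes modulaires de poids 1},
Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 507--530.

\bibitem{GV} E. Ghate and V. Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic
representations}, Ann. Inst. Fourier 54 (2004), 2143--2162.

\bibitem{Gouvea} F. Gouv\^ea, \emph{Where the slopes are}, J. Ramanujan Math. Soc. 16 (2001),
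75--99.

\bibitem{Jochnowitz} N. Jochnowitz, \emph{Congruences between systems of eigenvalues of
modular forms}, Trans. Amer. Math. Soc. 270 (1982), 269--285.

\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and
geometry of eigencurves}, arXiv:2302.07697.

\bibitem{MS} M. R. Murty and K. Sinha, \emph{Effective equidistribution of eigenvalues of
Hecke operators}, J. Number Theory 129 (2009), 681--714.

\bibitem{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular
curves}, Forum Math. Pi 10 (2022), e7; arXiv:2008.07099.

\bibitem{Ribet} K. Ribet, \emph{A modular construction of unramified $p$-extensions of
$\Q(\mu_p)$}, Invent. Math. 34 (1976), 151--162.

\bibitem{Roz} S. Rozensztajn, \emph{On the locus of 2-dimensional crystalline representations
with a given reduction modulo $p$}, Algebra Number Theory 14 (2020); arXiv:1705.01060.

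\bibitem{Scholl} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990),
419--430.

\bibitem{Wang} L. Wang, \emph{The local and global ghost theorems in the non-generic case},
preprint, arXiv:2609.16714.

\bibitem{Washington} L. Washington, \emph{Introduction to Cyclotomic Fields}, second edition,
Springer, 1997.

\end{thebibliography}

\end{document}
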